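\documentclass[a4paper,12pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
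\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\val}{val}

\title{Uniqueness of categorical crepant resolutions and\\
homological mirror symmetry at conifold points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every categorical crepant resolution of a compound $A$ singularity, such as the conifold, is the derived category of an ordinary crepant resolution. If the intrinsic mirror of an affine log Calabi-Yau variety with maximal boundary has isolated singularities of this type, it follows that homological mirror symmetry holds, up to a Brauer class, as soon as one Euler characteristic of wrapped Floer cohomology is non-zero.
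\end{abstract}

\section{Introduction}

The mirror of an affine variety need not be affine, and the conifold is the basic example in dimension three. For an open part of the smoothed conifold, Chan, Pomerleano and Ueda \cite{CPU} found that the spectrum of the degree zero symplectic cohomology is the nodal variety
\begin{equation}\label{eq:conifold}
 \{ (u,v,w_1,w_2) \in \bC^2 \times (\bC^\times)^2 \mid uv=(1+w_1)(1+w_2) \},
\end{equation}
and that two Lagrangian sections generate the derived category of a small resolution of its node. One would like to know whether the wrapped Fukaya category resolves such singularities in general.

Let $X$ be an \emph{affine log Calabi-Yau variety with maximal boundary} of dimension $n$. By this we mean the complement, in a smooth projective variety, of a simple normal crossing anticanonical divisor which supports an ample divisor and has a zero-dimensional stratum. Its \emph{intrinsic mirror} is
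$$
 Y=\Spec SH^0(X).
$$
Pomerleano \cite{Pom} proved that $Y$ is of finite type, and that the split-closed derived wrapped Fukaya category $D^\pi\cW(X)$ is linear over $Y$ with coherent morphism spaces. Under the assumption that $X$ has a \emph{homological section}, that is, a Lagrangian whose wrapped Floer cohomology is $SH^0(X)$, he showed that $D^\pi\cW(X)$ is a categorical crepant resolution of $Y$. If $Y$ is smooth, this gives homological mirror symmetry. If $Y$ is singular, it leads to a conjecture, formulated in \cite{Pom} after Kuznetsov \cite{Kuz}: categorical crepant resolutions are unique, and in dimension three they exist only when an ordinary crepant resolution does.

For terminal 3-folds, the theorems of Van den Bergh \cite{VdB1,VdB2} settle this among categories which have a tilting generator. Without that assumption, the conjecture appears to have been open even for the conifold. We prove it for \emph{compound $A$ singularities}, or $cA$ singularities for short. These are the rings
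\begin{equation}\label{eq:cA}
 R=\bC[[u,v,z_1,\dots,z_{n-1}]]/(uv-f(z)), \qquad f \ne 0, \quad f(0)=0.
\end{equation}
They include all normal hypersurface singularities whose quadratic part has rank at least two. Categorical crepant resolutions are defined in Definition \ref{df:ccr}; the definition asks for neither a $t$-structure nor a structure sheaf.

\begin{theorem}\label{th:local}
Let $\mathcal{C}$ be a categorical crepant resolution of the ring \eqref{eq:cA}, of any dimension. Then $f$ is a product of power series of order one, and there is an $R$-linear equivalence $\mathcal{C}\cong D^b\coh\Yt$ for a crepant resolution $\Yt\to\Spec R$.
\end{theorem}

In particular, $uv=z_1^2+z_2^3$ and the ordinary double points of dimension at least four have no categorical crepant resolution. For isolated singularities the local equivalences can be glued.

\begin{theorem}\label{th:global}
Let $Y$ be an affine variety with only isolated $cA$ singularities, and let $\mathcal{C}$ be a categorical crepant resolution of $Y$. Then $Y$ has a crepant resolution by an algebraic space. For every such resolution $\Yt$ one has
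$$
 \mathcal{C}\cong D^b\coh(\Yt,\alpha),
$$
where $\alpha\in H^2(\Yt,\mathbb{G}_m)$ extends the Brauer class of $\mathcal{C}$ at the generic point. In particular, this Brauer class determines $\mathcal{C}$.
\end{theorem}

If the intrinsic mirror $Y$ of $X$ is irreducible, then $D^\pi\cW(X)$ has the \emph{Euler form}
$$
 \chi(L_0,L_1)=\sum_i(-1)^i\rank_{SH^0(X)} HW^i(L_0,L_1).
$$

\begin{theorem}\label{th:hms}
Let $X$ be an affine log Calabi-Yau variety with maximal boundary. Assume that $Y$ is irreducible and that $\chi$ is not identically zero.
\begin{enumerate}
\item The completion of $D^\pi\cW(X)$ at any $cA$ point $y\in Y$ is the derived category of a crepant resolution of $\Spec\widehat{\mathcal{O}}_{Y,y}$.
\item If $Y$ has only isolated $cA$ singularities, then it has a crepant resolution $\Yt$ by an algebraic space, and there is an equivalence
\begin{equation}\label{eq:hms}
 D^\pi\cW(X)\cong D^b\coh(\Yt,\alpha)
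\end{equation}
linear over $Y$. The class $\alpha$ vanishes if $\chi$ takes the value $\pm1$.
\end{enumerate}
\end{theorem}

In the situation of (2), irreducibility is automatic, and \eqref{eq:hms} implies $\chi\neq0$. Homological mirror symmetry is therefore \emph{equivalent} to this numerical condition. A homological section $L$ has $\chi(L,L)=1$. Thus for $cA$ singularities the theorem removes the tilting generator from the criterion of \cite{Pom}, and replaces the homological section by a necessary condition. In the example \eqref{eq:conifold}, the whole category is determined by the Floer cohomology of one of the two sections.

Singular intrinsic mirrors have been treated before in families where the symplectic manifold can be described explicitly, notably surfaces \cite{HK,Var}, the conifold \cite{CPU,KS}, and sink-recurrent cluster varieties \cite{HS}. Theorem \ref{th:hms} needs no such description. It has two limitations: we do not prove that $\chi$ is always non-zero, although we expect it to be, and the method does not reach $cD$, $cE$ or more complicated singularities.

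The proof of Theorem \ref{th:local} constructs a tilting object. We restrict the unknown category to the nodal curve $z=0$. For an actual resolution, this restriction is mirror to a punctured cylinder, and the summands of a tilting bundle correspond to disjoint embedded arcs joining its two ends (cf.~\cite{BD,HKK,EL}). We show that duality alone forces enough of this picture to hold: an indecomposable object has at most two ends, objects with ends do not move in families, and their self-intersections can be removed by surgery. The surface only motivates the terminology and is not used in the proofs.

The sections are arranged as follows. Section \ref{sc:ccr} contains the definition and the known resolutions of $cA$ singularities. In Section \ref{sc:arcs} we introduce arcs, and in Section \ref{sc:first} we find one embedded arc. In Section \ref{sc:surgery} we prove that arcs are rigid and describe the surgery, which is used in Section \ref{sc:systems} to enlarge a system of embedded arcs. Theorems \ref{th:local} and \ref{th:global} are proved in Section \ref{sc:tilting}, and Theorem \ref{th:hms} in Section \ref{sc:fuk}.

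\section{Categorical crepant resolutions}\label{sc:ccr}

We work over $\bC$ with right modules. Tensor products of complexes are derived, $\hom$ is the derived complex of morphisms, and $\Hom^*$ is its cohomology.

Let $R$ be a normal Gorenstein domain, either of finite type or complete local with residue field $\bC$. Let $A$ be a dg $R$-algebra whose total cohomology is a finitely generated $R$-module. For $E,F\in\Perf A$ we set $\chi(E,F)=\sum_i(-1)^i\rank_R\Hom^i(E,F)$.

\begin{definition}\label{df:ccr}
The category $\Perf A$ is a \emph{categorical crepant resolution} of $R$ if the following conditions hold.
\begin{itemize}
\item[(C1)] If $R$ is of finite type, $A$ is smooth over $\bC$. If $R$ is complete, every dg $A$-module whose total cohomology is finitely generated over $R$ is perfect.
\item[(C2)] Zariski locally, $A\cong\hom_R(A,R)$ as $A\otimes_RA^\op$-modules.
\item[(C3)] Over the regular locus $A$ is a derived Azumaya algebra, and $\chi\ne0$.
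\item[(C4)] $\Perf A$ is not an orthogonal sum of two non-zero categories.
\end{itemize}
\end{definition}

Condition (C2) says that the relative Serre functor is trivial, which is strong crepancy in the sense of \cite{Kuz}. A derived Azumaya algebra on a regular scheme is \'etale locally Morita trivial, and its modules are the complexes twisted by a class in $H^2(-,\mathbb{G}_m)$ \cite{Toe}. The definitions in \cite{Kuz,Pom} include a fully faithful functor from $\Perf R$. Such a functor gives (C3) when it is an equivalence over the regular locus, but we do not require one.

\begin{lemma}\label{lm:completion}
If $R$ is of finite type and $A$ is smooth, then the completion $\widehat A=A\otimes_R\widehat R$ at a closed point satisfies \textup{(C1)}.
\end{lemma}

\begin{proof}
By smoothness there is a $d$ such that every $A$-module is a summand of a $d$-step extension of free modules. Hence a composite of $d$ morphisms of $A$-modules which are zero on cohomology is zero. Let $M_0$ be an $\widehat A$-module with finitely generated cohomology. Define $M_{i+1}$ as the cone of a map from a finite free $\widehat A$-module to $M_i$ which is surjective on cohomology. Then $M_0\to M_d$ vanishes over $A$. It vanishes over $\widehat A$ too, since restriction to $A$ is fully faithful on complete modules. So $M_0$ is a summand of the fiber of this map, which is perfect.
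\end{proof}

From now until the end of the proof of Theorem \ref{th:local}, $R$ is the ring \eqref{eq:cA}. Blowing up the ideals $(u,y_1\cdots y_i)$ gives a toric crepant resolution of $\{uv=y_1\cdots y_m\}$. It is flat over $\bC^m$ and covered by charts $\{a_ib_i=y_i\}$, and the pull-backs of these ideals for $0\le i<m$ form a tilting bundle \cite{VdB1}. Given a factorization $f=f_1\cdots f_m$ into non-units, base change along $y_i\mapsto f_i$ gives a crepant morphism $\Yt_{f_\bullet}\to\Spec R$ and the following known statement.

\begin{proposition}[{cf.~\cite[Section 5]{IW}}]\label{pr:models}
The scheme $\Yt_{f_\bullet}$ has a tilting bundle with endomorphism algebra $\End_R\bigl(\bigoplus_{i=0}^{m-1}(u,f_1\cdots f_i)\bigr)$. It is regular if and only if every $f_i$ has order one.
\end{proposition}

\begin{lemma}\label{lm:chain}
Every maximal Cohen-Macaulay $R$-module of rank one is isomorphic to $(u,g)$ for a divisor $g$ of $f$. If $g$ and $g'$ divide $f$ and $\Hom_R((u,g),(u,g'))$ is maximal Cohen-Macaulay, then one of $g$, $g'$ divides the other.
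\end{lemma}

\begin{proof}
A non-free module of this kind has a matrix factorization of size two. By Kn\"orrer periodicity \cite{Kno} it comes from a factorization of $f$ of size one, which proves the first claim.

Inverting $u$ shows that the class group of $\bC[[z]][u,v]/(uv-f)$ is the free abelian group on the prime factors of $f$ modulo $[f]$, and that $(u,g)$ has class $[g]$. These ideals are homogeneous for $\deg u=-\deg v=1$, so this group injects into the class group of $R$ by the graded Nakayama lemma. Hence $[g']-[g]=[g'']+k[f]$ for a divisor $g''$ of $f$ and an integer $k$. If $k\geq0$ then $g$ divides $g'$, and if $k<0$ then $g'$ divides $g$.
\end{proof}

\section{Self-dual orders and arcs}\label{sc:arcs}

Fix a categorical crepant resolution $\Perf A$ of $R$, and put
$$
 O=R/(z)=\bC[[u,v]]/(uv),\qquad t=u+v,\qquad K=O[t^{-1}]=K_u\times K_v,
$$
where $K_u=\bC((u))$ and $K_v=\bC((v))$. The maximal ideal $\fm$ of $O$ is the conductor of the normalization $\widetilde O=\bC[[u]]\times\bC[[v]]$. Let $B=A\otimes_RO$ and $\cB=\Perf B$. This category is Krull-Schmidt, because $O$ is complete.

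The two generic points of $\Spec O$ are regular points of $\Spec R$, and their fields have trivial Brauer groups. By (C3) we obtain a \emph{generic fiber} functor
$$
 V=(V_u,V_v):\cB\to\Perf K,
$$
which becomes fully faithful when $t$ is inverted. An object or a morphism is \emph{torsion} if $V$ kills it. We write $N^*(E,F)\subset\Hom^*(E,F)$ for the space of torsion morphisms, and $L^*(E,F)\subset\Hom_K^*(VE,VF)$ for the quotient lattice. The quantity to be minimized is
$$
 h(E)=\dim_\bC N^*(E,E).
$$
If the connecting morphism of a triangle $F'\to F\to F''$ is torsion, then the generic fibers form a short exact sequence. It follows that
\begin{equation}\label{eq:exact}
 N^*(E,F')\to N^*(E,F)\to N^*(E,F'')
\end{equation}
is exact, and similarly in the first variable.

Condition (C2) gives traces $\tr:\End^0(E)\to O$ and natural quasi-isomorphisms $\hom(F,E)\cong\hom_O(\hom(E,F),O)$. On generic fibers the trace is $(c_u\str,c_v\str)$, where $\str$ is the supertrace. We claim that $c_u\in K_u$ and $c_v\in K_v$ have valuation zero. Indeed, \'etale locally on the regular locus of $R$, the trace of $\Perf A$ is a unit times the supertrace. By (C3) there is an object $E\in\Perf A$ of non-zero rank. Then $\tr(\id_E)\in R$ vanishes nowhere on the regular locus, so it is a unit of the normal ring $R$. This proves the claim.

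\begin{lemma}\label{lm:duality}
One has $L^i(F,E)=\{g\mid\tr(g\,L^{-i}(E,F))\subset O\}$, and there is a perfect pairing $N^i(F,E)\times N^{1-i}(E,F)\to\bC$, natural in $E$ and $F$.
\end{lemma}

\begin{proof}
Since $O$ has injective dimension one, there is an exact sequence
$$
 0\to\Ext^1_O(\Hom^{1-i}(E,F),O)\to\Hom^i(F,E)\to\Hom_O(\Hom^{-i}(E,F),O)\to0.
$$
The last term is torsion-free. By local duality the first term is the $\bC$-dual of $N^{1-i}(E,F)$.
\end{proof}

Let $\Sigma=\prod_\beta M_{r_\beta}(K_\beta)$ be a finite product of matrix algebras, called \emph{blocks}, with $K_\beta\in\{K_u,K_v\}$. Let $\tau=\sum_\beta c_\beta\tr_\beta:\Sigma\to K$, where each $c_\beta\in K_\beta$ has valuation zero. An $O$-order $\fA\subset\Sigma$ is \emph{self-dual} if $\fA=\{g\mid\tau(g\fA)\subset O\}$. An \emph{Iwahori order} in a block is the preimage, in a maximal order, of the upper triangular matrices over the residue field.

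\begin{lemma}\label{lm:orders}
Let $\fA$ be a self-dual order.
\begin{enumerate}
\item A primitive idempotent of $\fA$ has rank one in exactly two blocks, and vanishes in the others.
\item If $\fA/\rad\fA\cong\bC^s$, then there are Iwahori orders $\fH_\beta$ such that $\fA\subset\prod\fH_\beta$ and $\rad\fA=\prod\rad\fH_\beta$. Moreover $\fA$ surjects onto each $\fH_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $\fA/\rad\fA\cong\bC^s$, and choose a maximal order $\Gamma\supset\fA$. The dual of $\Gamma$ is $\fm\Gamma$, so $\fm\Gamma\subset\fA$. The form $\tau$ induces a non-degenerate form on $\Gamma/\fm\Gamma=\prod M_{r_\beta}(\bC)$ with values in $\widetilde O/O\cong\bC$, and $\fA/\fm\Gamma$ is its own orthogonal. The nilpotent algebra $\rad\fA/\fm\Gamma$ is strictly upper triangular in suitable bases. Hence
\begin{equation}\label{eq:count}
 \frac12\sum_\beta r_\beta^2=\dim\fA/\fm\Gamma\le s+\sum_\beta\binom{r_\beta}{2},
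 \qquad\text{that is,}\qquad \sum_\beta r_\beta\le2s.
\end{equation}
Suppose $s=1$. Since $\sum r_\beta^2$ is even, we have $\sum r_\beta=2$. A single block of size two is impossible, as $\tau(1)=2c_\beta$ would not lie in $O$. Applying this to the self-dual order $e\fA e$, for a primitive idempotent $e$, proves (1).

By (1), equality holds in \eqref{eq:count} for every $s$. So $\rad\fA/\fm\Gamma$ is the whole strictly upper triangular algebra, and $\fA$ lies in the idealizer $\prod\fH_\beta$ of its radical. Surjectivity follows from (1).
\end{proof}

\begin{definition}
An \emph{arc} is an indecomposable object which is not torsion. An arc $E$ is \emph{embedded} if $h(E)=0$, and \emph{bridging} if $V_uE$ and $V_vE$ are both non-zero.
\end{definition}

\begin{corollary}\label{cr:arcs}
The generic fiber of an arc has total dimension two. If the arc is not bridging, this fiber lies in two degrees of opposite parity. If $E$ is bridging, then $L^*(E,E)=O$, and the parity of $\deg V_uE-\deg V_vE$ is independent of $E$. Bridging arcs exist.
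\end{corollary}

\begin{proof}
The order $L^0(E,E)$ is local and self-dual. It has one block for each branch and each degree $i$, with constant $(-1)^ic_u$ or $(-1)^ic_v$. Lemma \ref{lm:orders} and the condition $\tr(\id_E)\in O$ give all but the last claim. An object of non-zero rank has a bridging summand, since the other indecomposables have rank zero.
\end{proof}

\section{The first embedded arc}\label{sc:first}

We prove the following in this section.

\begin{proposition}\label{pr:first}
There is an embedded bridging arc.
\end{proposition}

Let $E$ be a bridging arc with $h(E)>0$. By Lemma \ref{lm:duality}, the lowest and the highest degree of $N^*(E,E)$ are $-d$ and $d+1$ for some $d\geq0$. Let $e$ be the odd one of these two numbers, and choose $0\ne\phi\in N^e(E,E)$. Let $x$ be a variable of even degree $1-e$. For $k\geq2$ the number $2+k(e-1)$ is outside $[-d,d+1]$, so $\End^{2+k(e-1)}(E)=0$. Hence $\phi x$ extends to a solution $b(x)=\sum_{k\geq1}b_kx^k$ of $db+b^2=0$ in $\hom(E,E)[[x]]$. Consider the twisted complexes
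$$
 Z_m=(E\otimes\bC[x]/(x^m),\ d+b(x))\in\cB.
$$
After inverting $t$ the cohomology of $\hom(E,E)$ is even, so $b$ becomes gauge trivial. Fixing one trivialization gives compatible identifications $VZ_m=VE\otimes\bC[x]/(x^m)$.

By parity, $Z_m$ is a sum of $m$ bridging arcs and a torsion object. Let $m_1,m_2,\dots$ be the multiplicities of these arcs, counted up to shift. The algebra $L^*(Z_m,Z_m)$ is a self-dual order in $M_m(K_u)\times M_m(K_v)$. By Lemma \ref{lm:orders} and Morita equivalence, its projection $L_m$ to $M_m(K_u)$ is a hereditary order with diagonal blocks of sizes $m_i$. Any two maximal orders have relative index zero, so the index of $L_m$ relative to $M_m(\bC[[u]])$ is
\begin{equation}\label{eq:index}
 \ell_m=\frac12\Bigl(m^2-\sum_im_i^2\Bigr).
\end{equation}

\begin{lemma}\label{lm:growth}
There is an integer $a$ such that $|\ell_m-am^2|$ grows at most linearly in $m$.
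\end{lemma}

\begin{proof}
Put $I_m=(x^m,y^m)$. As a bimodule over $\bC[x]$, the space $\End_\bC(\bC[x]/(x^m))$ is a shift of $\bC[x,y]/I_m$. So, up to shift, $\hom(Z_m,Z_m)$ is the reduction modulo $I_m$ of the single complex
$$
 \hom(E,E)[[x,y]],\qquad g\mapsto dg+b(x)g-(-1)^{\deg g}g\,b(y).
$$
This complex is $(x,y)$-adically complete with reduction $\hom(E,E)$, so its total cohomology $H$ is finitely generated over $T=\bC[[t,x,y]]$. (If $\deg x\neq0$, it is a finitely generated graded $\bC[[t]][x,y]$-module, and we pass to its completion.) The gauge trivialization gives
\begin{equation}\label{eq:generic}
 H\otimes_T\bC((t))[[x,y]]\cong K_u[[x,y]]\times K_v[[x,y]].
\end{equation}
It identifies $M_m(K_u)$ with $K_u[[x,y]]/I_m$, and $M_m(\bC[[u]])$ with $T/I_m$.

We first show that the cokernel of $H\to\End^*(Z_m)$ has length at most linear in $m$. By \eqref{eq:generic} there is an exact sequence $0\to T^2\to H\to Q\to0$ such that $Q/(x,y)Q$ has finite length. Then $Q$ is finite over $\bC[[x,y]]$. The length in question is bounded by that of $\Tor_{>0}(H,\bC[[x,y]]/I_m)$, which embeds in $\Tor_{>0}(Q,\bC[[x,y]]/I_m)$. The latter grows at most linearly, because $Q$ has a free submodule with quotient of dimension at most one.

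It remains to compute the index of the image of $H$. The image of $H$ in $K_u[[x,y]]$ is a torsion-free $T$-module, and it has rank one since the projection kills $vH$. As $T$ is factorial, this image is $gJ$, where $J\subset T$ is an ideal with $\dim T/J\le1$ and $g$ lies in the fraction field of $K_u[[x,y]]$. By \eqref{eq:generic}, $gJ$ generates $K_u[[x,y]]$. So $J$ is principal at the prime $(x,y)$, hence not contained in it, and $g$ is a unit of $K_u[[x,y]]$. Now the length of $T/(J+I_m)$ grows at most linearly, and multiplication by $g$ on $K_u[[x,y]]/I_m$ has determinant $g(0,0)^{m^2}$. The lemma holds with $a=\val g(0,0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:first}]
By \eqref{eq:index} we have $0\le\ell_m<m^2/2$, so the integer $a$ is zero. Since $m\cdot\max m_i\geq\sum m_i^2$, there is a constant $C$ such that some bridging arc occurs at least $m-C$ times in $Z_m$, up to shift.

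The inclusion of the subobject into $Z_2$ kills $\phi$, so \eqref{eq:exact} gives $h(Z_2)\le4h(E)-1$. The object $Z_{2m}$ is built from $m$ shifts of $Z_2$ by torsion connecting morphisms. Hence it contains a bridging arc $E'$ with
$$
 (2m-C)^2h(E')\le h(Z_{2m})\le m^2(4h(E)-1).
$$
For large $m$ this forces $h(E')<h(E)$, and we conclude by induction.
\end{proof}

\section{Rigidity and surgery}\label{sc:surgery}

The construction of Section \ref{sc:first} does not control which arc it produces. To find further embedded arcs we use a single cone, taken over torsion endomorphisms of all degrees at once.

Let $\Theta=\bC[\theta,\theta^{-1}]$ be the graded associative algebra with $\deg\theta=1$, and let $\cB_\Theta=\Perf(B\otimes\Theta)$. This is a 2-periodic Krull-Schmidt category, and we again call its indecomposable non-torsion objects arcs. For $E\in\cB$ put $E_\Theta=E\otimes\Theta$. Then $\Hom^i(E_\Theta,F_\Theta)\cong\Hom^*(E,F)$ for every $i$. In particular $E_\Theta$ is indecomposable if $E$ is.

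The coefficient of $\theta$ is a non-degenerate graded symmetric trace on $\Theta$. So Lemma \ref{lm:duality} holds in $\cB_\Theta$ with degrees shifted by one: $L^i$ is dual to $L^{1-i}$, and there is a natural perfect pairing
\begin{equation}\label{eq:N1}
 N^1(G,G')\times N^1(G',G)\to\bC.
\end{equation}
Write $\Lb(G,G')=L^*(G,G')/(\theta^2-1)$. Generic fibers are free over $K_u\otimes\Theta$ and $K_v\otimes\Theta$, and $\Theta/(\theta^2-1)\cong\bC\times\bC$. Hence $\Lb(G,G)$ is a self-dual order, with at most four blocks and constants $\pm c_u/2$, $\pm c_v/2$.

A \emph{family} over a smooth irreducible affine variety $S$ is a perfect $B\otimes\Theta\otimes\bC[S]$-module $\cZ$ which, after inverting $t$, is isomorphic to $G\otimes\bC[S]$ for some $G\in\cB_\Theta$. We write $\cZ_s$ for its fiber at a closed point.

\begin{proposition}\label{pr:rigid}
Only finitely many arcs occur as summands of the fibers of a family $\cZ$. For general $s$, every morphism from one of these arcs to $\cZ_s$ lifts to $\cZ$.
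\end{proposition}

The proof uses the familiar fact that a constructible relation cannot totally order an infinite set.

\begin{proof}
Clearing denominators gives morphisms $j:G\otimes\bC[S]\to\cZ$ and $q:\cZ\to G\otimes\bC[S]$ with both composites equal to $t^c$. We use $j$ to identify all the generic fibers. Then each $\Lb(\cZ_s,\cZ_{s'})$ is a lattice in $\Sigma=\Lb(G,G)[t^{-1}]$, lying between $t^c\Lb(G,G)$ and $t^{-c}\Lb(G,G)$.

This lattice depends constructibly on $(s,s')$. Indeed, the maps $g\mapsto qgj$ from $\hom(\cZ_s,\cZ_{s'})$ to $\hom(G,G)$ are the fibers of a chain map over $S\times S$. Its cone has periodic cohomology, which is killed by a power of $t$ and hence finite over $\bC[S\times S]$ in each degree. Stratify $S\times S$ by smooth varieties on which the restricted cone has locally free cohomology. On each stratum, the image of $g\mapsto qgj$ is the fiberwise kernel of a map from $\End^*(G)$ to a vector bundle, and this map kills $t^{2c}\End^*(G)$.

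Suppose that there are arcs $W_1,W_2,\dots$, pairwise non-isomorphic up to shift, such that $W_i$ is a summand of $\cZ_{s_i}$. Choose a primitive idempotent $e_i\in\Lb(W_i,W_i)\subset\Sigma$. By Lemma \ref{lm:orders} we may assume that all $e_i$ have rank one in the same block $M_r(K_\beta)$. Write this component as $w_i\otimes w_i^*$, where $w_i\in K_\beta^r$ is integral and primitive. The covectors $w_i^*$ have poles of bounded order. Put
$$
 \nu_{ik}=\min\{\val w_k^*(gw_i)\mid g\in\Lb(\cZ_{s_i},\cZ_{s_k})\}.
$$
For $i\ne k$, the idempotent $e_i\oplus e_k$ cuts out a self-dual order with semisimple quotient $\bC^2$. Its projection to the block $\beta$ is an Iwahori order of size two, and therefore
\begin{equation}\label{eq:parity}
 \nu_{ik}+\nu_{ki}=1.
\end{equation}
The $\nu_{ik}$ are bounded below, so by \eqref{eq:parity} they are bounded. Let $p_i$ consist of $s_i$ and the truncations of $w_i$ and $w_i^*$ at a fixed large order. The $p_i$ are points of one variety, and $\nu_{ik}=\nu(p_i,p_k)$ for a constructible function $\nu$.

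Let $\Omega$ be a minimal closed subset which contains $p_i$ for infinitely many $i$. It is irreducible, so $\nu$ is constant on a dense open subset of $\Omega\times\Omega$, which we take to be symmetric. By minimality, this open set contains $(p_i,p_k)$ for some $i\neq k$. Then $\nu_{ik}=\nu_{ki}$, contradicting \eqref{eq:parity}.

Finally, let $W$ be one of the finitely many arcs. In each degree, the kernel and the cokernel of $\Hom^*(W,G)\otimes\bC[S]\to\Hom^*(W,\cZ)$ are finite over $\bC[S]$, and the kernel lies in $N^*(W,G)\otimes\bC[S]$. By generic freeness, $\Hom^*(W,\cZ)$ is flat over a dense open subset of $S$. For $s$ in this subset it surjects onto $\Hom^*(W,\cZ_s)$.
\end{proof}

\begin{corollary}\label{cr:gradable}
Every arc $W$ of $\cB_\Theta$ is isomorphic to $E_\Theta$ for an arc $E$ of $\cB$.
\end{corollary}

\begin{proof}
Regard $W$ as a $B$-module, and put $\cZ=W\otimes_\bC\Theta$. The automorphism $w\otimes\xi\mapsto w\theta\otimes\theta^{-1}\xi$ makes $\cZ$ a module over $B\otimes\Theta\otimes\bC[\lambda^{\pm1}]$. Applied to a module induced from $B$, this construction gives a constant family. Since $W$ is perfect and $W[t^{-1}]$ is induced, $\cZ$ is a family over $\bC^\times$. Its fiber $\cZ_\lambda$ is $W$ with the action of $\theta$ rescaled.

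By Proposition \ref{pr:rigid}, a general $\cZ_\lambda$ is a retract of $\cZ$. Now $\cZ$ is a filtered colimit of modules $F_\Theta$ with $F\in\cB$, and $\cZ_\lambda$ is compact. So $\cZ_\lambda$ is a summand of some $F_\Theta$, and by the Krull-Schmidt property it is $E_\Theta$ for an arc $E$. Rescaling $\theta$ back does not change $E_\Theta$.
\end{proof}

\begin{proposition}\label{pr:surgery}
Let $E\in\cB$ be an arc with $h(E)>0$, and put $G=E_\Theta$. For general $\Phi\in N^1(G,G)$, the object $Z$ in the triangle
$$
 G\xrightarrow{\ i\ }Z\xrightarrow{\ p\ }G\xrightarrow{\ \Phi\ }G[1]
$$
has a summand $E'_\Theta$, where $E'$ is an arc with $h(E')<h(E)$.
\end{proposition}

\begin{proof}
The vector space $S=N^1(G,G)$ has dimension $h=h(E)$, and the objects $Z$ are the fibers of a family over $S$. By Corollaries \ref{cr:arcs} and \ref{cr:gradable}, $Z$ is the sum of a torsion object and $W=E'_\Theta\oplus E''_\Theta$ for two arcs $E'$ and $E''$. Let $\iota:W\to Z$ and $\rho:Z\to W$ be the inclusion and the projection. It suffices to show that $\dim N^1(W,W)<2h$.

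The first-order deformation of $Z$ in a direction $\eta\in S$ has class $\pm i\eta p$. By Proposition \ref{pr:rigid}, $\iota$ lifts to this deformation, so
\begin{equation}\label{eq:KS}
 \rho i\,\eta\,p\iota=0\qquad\text{for all }\eta\in S.
\end{equation}
Let $\psi\in N^1(W,W)$ and $\Psi=\iota\psi\rho$. Pairing \eqref{eq:KS} with $\psi$ and using the naturality of \eqref{eq:N1}, we get $p\Psi i=0$. By \eqref{eq:exact}, $\Psi i$ lies in $iS$. This space has dimension at most $h-1$, because $i\Phi=0$.

Suppose that $\Psi i=0$. Then $\Psi=gp$ with $g\in N^1(G,Z)$, and $\psi=\rho gp\iota$. By \eqref{eq:KS} this depends only on the class of $g$ in $N^1(G,Z)/iS$, which embeds in $S$ by \eqref{eq:exact}. So such $\psi$ form a space of dimension at most $h$. Altogether $\dim N^1(W,W)\le2h-1$.
\end{proof}

\section{Systems of embedded arcs}\label{sc:systems}

An \emph{arc system} is a non-zero sum $P=P_1\oplus\dots\oplus P_m$ of pairwise non-isomorphic bridging arcs, such that $\Lambda=\End^*(P)$ is torsion-free and concentrated in degree zero. Fix such a system, normalize $V$ so that $VP$ lies in degree zero, and let
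$$
 \sF=\hom(P,-):\cB\to D^b(\operatorname{mod}\Lambda).
$$
We call an arc $E$ \emph{new} if $\sF E$ is not perfect and has torsion-free cohomology.

\begin{proposition}\label{pr:new}
If $\sF G$ is not perfect for some $G\in\cB$, then there is a new arc which is embedded and bridging.
\end{proposition}

We begin with the modules over $\Lambda$. Self-duality gives $\hom_\Lambda(-,\Lambda)\cong\hom_O(-,O)$. Hence $\sF$ is bijective on morphisms into $P$, and torsion-free $\Lambda$-modules have no higher extensions into $\Lambda$. We use the word \emph{stable} for notions in the quotient $D^b(\operatorname{mod}\Lambda)/\Perf\Lambda$. Between torsion-free modules, stable morphisms of positive degree are the usual extension classes, and a homomorphism is stably zero if and only if it factors through a projective \cite{Buc}.

By Lemma \ref{lm:orders}, $\Lambda\subset\fH_u\times\fH_v$ has the same radical as this product and surjects onto both factors. A torsion-free module which is generically simple lies on one branch, and is an indecomposable projective over $\fH_u$ or $\fH_v$. We denote these modules by $M_a$.

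If $M_a=e\fH_u$, its projective cover is $e\Lambda$, and the kernel $e\rad\fH_v$ is a module $M_{a'}$ on the other branch. In particular no $M_a$ is perfect. A non-invertible map $M_b\to M_a$ lands in $e\rad\fH_u\subset e\Lambda$, so it factors through the projective cover. The same holds with $u$ and $v$ exchanged. Consequently:
\begin{quote}
$(*)$ A non-zero stable morphism $M_a\to M_b[k]$ is invertible, and then $k$ is even if and only if $M_a$ and $M_b$ lie on the same branch.
\end{quote}

\begin{lemma}\label{lm:matrix}
If $E$ is a new arc, then $\sF E\cong M_a[-i]\oplus M_b[-j]$. The summands can be ordered so that, for every homogeneous endomorphism $\phi$ of $E$, the entry of $\sF\phi$ from $M_b$ to $M_a$ is stably zero. If $\phi$ is torsion, only the entry from $M_a$ to $M_b$ can be non-zero.
\end{lemma}

\begin{proof}
The cohomology of $\sF E$ has generic length two. If it lies in two degrees, it consists of some $M_a$ and $M_b$. The class which glues them vanishes, since otherwise $\sF E$ would be perfect by $(*)$. If it lies in one degree, then $E$ is bridging and $\sF E$ is a submodule of the sum $M_a\oplus M_b$ of its projections to the two branches. This submodule contains $\rad M_a\oplus\rad M_b$. If it were proper, it would have simple top, and would be projective by comparison of ranks.

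By $(*)$ and Corollary \ref{cr:arcs}, the stable matrix of an endomorphism is diagonal in even degrees and anti-diagonal in odd degrees. Since $\End^*(E)$ is bounded and $\End^0(E)$ is local, a homogeneous endomorphism whose stable matrix is not nilpotent is an automorphism of degree zero.

Suppose that $\phi$ has a stably non-zero entry from $M_a$ to $M_b$, and $\psi$ has one from $M_b$ to $M_a$. Then $\psi\phi$ is an automorphism. So $\phi$ is an isomorphism of odd degree, which contradicts boundedness. This gives the ordering.

If $\phi$ is torsion, its stable matrix is nilpotent, so the diagonal entries are stably zero. Moreover $\sF\phi$ is zero on cohomology, so its entries are extension classes of positive degree. Such a class vanishes if it is stably zero.
\end{proof}

For a new arc $E$, let $\delta(E)$ be the largest $k$ such that some torsion endomorphism has a non-zero entry in $\Ext^k(M_a,M_b)$. We put $\delta(E)=0$ if $\sF$ kills all torsion endomorphisms. The next lemma slides one end of $E$ along $P$.

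\begin{lemma}\label{lm:slide}
For every new arc $E$ there is a new arc $E'$ such that $h(E')\le h(E)$ and $\delta(E')\le\max\{\delta(E)-1,0\}$, and exactly one of $E$ and $E'$ is bridging.
\end{lemma}

\begin{proof}
The projective cover of $M_a$ corresponds to a morphism $p:P_l[-i]\to E$. Let $s:E\to E^+=\Cone(p)$ be the natural map. Then $\sF E^+\cong M_{a'}[1-i]\oplus M_b[-j]$, and $\sF s$ is a diagonal stable isomorphism. The object $E^+$ is the sum of a new arc $E'$ and a torsion object killed by $\sF$. Exactly one of $E$ and $E'$ is bridging, since $M_a$ and $M_{a'}$ lie on different branches.

Let $\psi$ be a homogeneous torsion endomorphism of $E^+$. By Lemma \ref{lm:duality} we have $N^*(E^+,P)=0$, so $\psi=s\psi'$ for some $\psi':E^+\to E$. We claim that $\psi'$ can be chosen to be torsion. On cohomology, $\sF\psi'$ takes values in the kernel $M_a$ of $\sF s$. It vanishes on $M_{a'}$, which lies on the other branch. On $M_b$ it is an entry of $\sF(\psi's)$, so by Lemma \ref{lm:matrix} it factors through the projective cover of $M_a$. Since $\sF$ is bijective on morphisms into $P$, we can subtract from $\psi'$ a morphism through $p$ so that $\sF\psi'$ becomes zero on cohomology. Then $\psi'$ is torsion, and $s\psi'$ is unchanged.

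Thus $N^*(E^+,E)\to N^*(E^+,E^+)$ is surjective. Dually, $\psi\mapsto\psi s$ is injective on $N^*(E^+,E^+)$. Since $\psi s=s\phi$ with $\phi=\psi's\in N^*(E,E)$, we obtain $h(E^+)\le h(E)$. The same equation shows that $\psi$ and $\phi$ have the same stable matrix. If its entry lies in $\Ext^k(M_a,M_b)$ for $\phi$, then it lies in $\Ext^{k-1}(M_{a'},M_b)$ for $\psi$. This gives the bound on $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:new}]
Take a projective resolution of $\sF G$, and discard its terms below a sufficiently low degree. The resulting perfect complex is $\sF G'$ for an object $G'$ generated by $P$, and it comes with a morphism $G'\to G$. The image of the cone under $\sF$ is a shifted syzygy module, which is torsion-free and not perfect. So some indecomposable summand of this cone is a new arc.

Choose a new arc $E$ for which $(h(E),\delta(E))$ is lexicographically minimal. Then $\delta(E)=0$ by Lemma \ref{lm:slide}. Suppose that $h(E)>0$, and take $\Phi$, $Z$ and $E'$ as in Proposition \ref{pr:surgery}. Regard $E_\Theta$ and $Z$ as $B$-modules. Since $\delta(E)=0$ we have $\sF\Phi=0$, so $\sF Z$ is a direct sum of shifts of $M_a$ and $M_b$. The non-zero complex $\sF E'$ is a summand of $\sF Z$, so it has torsion-free cohomology. It is not perfect, since otherwise it would be a summand of a finite subsum, contrary to the Krull-Schmidt property. Hence $E'$ is new, contradicting minimality.

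Therefore $E$ is embedded. If it is not bridging, we apply Lemma \ref{lm:slide} once more.
\end{proof}

\section{Tilting objects and uniqueness}\label{sc:tilting}

\begin{proof}[Proof of Theorem \ref{th:local}]
Let $E$ be an embedded bridging arc, so that $\End^*(E)=O$. We lift the differential of a semi-free model of $E$ order by order in $z$. The obstructions lie in $\End^2(E)\otimes(z)^k/(z)^{k+1}=0$. In the limit we get a $z$-adically complete $A$-module $\widetilde E$ with $\widetilde E\otimes_RO\cong E$. By the derived Nakayama lemma it has finitely generated cohomology, so it is perfect by (C1), and $\hom(\widetilde E,\widetilde E)\cong R$.

By (C3), $\widetilde E$ is then a shifted line bundle, \'etale locally on the regular locus. This locus is connected. So for two embedded bridging arcs $E$ and $F$, the complex $\hom(\widetilde E,\widetilde F)$ is a line bundle in a single degree there. In particular, the two generic fibers of $\hom(E,F)$ lie in the same degree.

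Let $P=P_1\oplus\dots\oplus P_m$ be an arc system, with lift $\Pt$. The reduction of $\hom(\Pt,\Pt)$ is a torsion-free $O$-module in degree zero. Hence $\widetilde\Lambda=\End^*(\Pt)$ is a maximal Cohen-Macaulay $R$-module in degree zero. Put $J_i=\Hom(\Pt_1,\Pt_i)$. The map $\widetilde\Lambda\to\End_R(\bigoplus J_i)$ is an isomorphism on the regular locus. Both sides are reflexive, so it is an isomorphism. The $J_i$ are pairwise non-isomorphic and $J_1=R$. By Lemma \ref{lm:chain}, after reordering,
\begin{equation}\label{eq:flag}
 J_i\cong(u,f_1\cdots f_{i-1})
\end{equation}
for a factorization $f=f_1\cdots f_m$ into non-units. In particular $m$ is at most the order of $f$.

Arc systems exist by Proposition \ref{pr:first}; take one with $m$ maximal. If there were a new embedded bridging arc, then by the second paragraph and Lemma \ref{lm:duality} a shift of it could be added to $P$. So Proposition \ref{pr:new} shows that $\hom(P,B)$ is perfect over $\Lambda=\widetilde\Lambda/(z)$. Hence $\hom(\Pt,A)$ is perfect over $\widetilde\Lambda$, as one sees by tensoring with the simple modules.

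The cone $A'$ of $\hom(\Pt,A)\otimes_{\widetilde\Lambda}\Pt\to A$ is therefore perfect, and $\hom(\Pt,A')=0$. By (C2) also $\hom(A',\Pt)=0$, so $A'=0$ by (C4). Thus $\Pt$ is a tilting object. By \eqref{eq:flag} and Proposition \ref{pr:models}, $\Perf A\cong\Perf\Yt_{f_\bullet}$. Condition (C1) says that every coherent sheaf on $\Yt_{f_\bullet}$ is perfect. So $\Yt_{f_\bullet}$ is regular, and all the $f_i$ have order one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
Write $\mathcal{C}=\Perf A$. Let $U$ be the regular locus of $Y$. For a singular point $y$, let $Y_y=\Spec\widehat{\mathcal{O}}_{Y,y}$ and $U_y=Y_y\setminus\{y\}$. Completion does not change the objects supported at $y$. This gives formal gluing: a presentable $Y$-linear category is the fiber product of its base changes to $U$ and $\coprod Y_y$ over its base change to $\coprod U_y$.

The completion of $A$ at $y$ satisfies (C1) by Lemma \ref{lm:completion}, and it inherits (C2) and (C3). If it had an orthogonal decomposition, one factor would vanish on $U_y$ by (C3), and would split off from $\Perf A$ by formal gluing. So (C4) holds too, and Theorem \ref{th:local} applies. A singular point $uv=f_1\cdots f_m$ with $m\geq2$ is isolated only if $n\le3$. The resolutions of the $Y_y$ algebraize to a crepant resolution of $Y$ by Artin's theorem on formal modifications \cite{Art}.

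Now let $\Yt$ be any crepant resolution, and let $\Yt_y$ be its base change to $Y_y$. The fibers of $\Yt_y\to Y_y$ have dimension at most one, so this morphism is projective. For $n=2$ it is the minimal resolution. For $n=3$ any two such resolutions are connected by flops, and so are derived equivalent over $Y_y$ \cite{Bri,VdB1}. Hence the completion of $\Perf A$ at $y$ is $\Perf\Yt_y$.

Over $U$, the algebra $A$ defines a class $\alpha\in H^2(U,\mathbb{G}_m)$, and we have just seen that $\alpha$ vanishes on each $U_y$. So it has no residue along exceptional divisors, and extends to $\Yt$ by purity. Its pull-back to the regular scheme $\Yt_y$ is generically trivial, hence trivial.

We now have equivalences between $D(A)$ and $D_{\mathrm{qc}}(\Yt,\alpha)$ over $U$ and over each $Y_y$. On $U_y$ they differ by a linear autoequivalence of $D_{\mathrm{qc}}(U_y)$, that is, by a shifted line bundle. This line bundle extends to $\Yt_y$, and we use the extension to correct the equivalence over $Y_y$. The equivalences then glue. Passing to compact objects, which on the right are the perfect twisted complexes \cite{HR}, proves the theorem.
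\end{proof}

\section{Wrapped Fukaya categories}\label{sc:fuk}

Let $X$ be an affine log Calabi-Yau $n$-fold with maximal boundary, and let $R=SH^0(X)$. We use only the following input from Floer theory.

\begin{theorem}\label{th:input}
\begin{enumerate}
\item \textup{(\cite{GP}, \cite[Theorems 1.1 and 1.2]{Pom})} One has $SH^i(X)=0$ for $i<0$. The ring $R$ is finitely generated, and it has an exhaustive non-negative filtration whose associated graded ring is the Stanley-Reisner ring of the boundary. Wrapped Floer cohomology groups are finitely generated over $R$.
\item \textup{(\cite{CDGG,GPS,Gan})} One has $D^\pi\cW(X)\cong\Perf A$ for a smooth dg algebra $A$ with $\hom_{A^e}(A,A^e)\cong A[-n]$, where $A^e=A\otimes_\bC A^\op$. The closed-open map $SH^*(X)\to HH^*(A)$ is an isomorphism.
\item \textup{(\cite[Section 5]{Pom})} The algebra $A$ can be chosen to be $R$-linear, with $R$ acting through the closed-open map.
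\end{enumerate}
\end{theorem}

The Stanley-Reisner ring is reduced of dimension $n$, and its part of weight zero is $\bC$. So $Y=\Spec R$ is reduced, connected and of dimension $n$. In particular it is irreducible if it is normal. From now on we assume the hypotheses of Theorem \ref{th:hms}. Let $\omega$ be the dualizing complex of $Y$, which is $\Omega^n[n]$ on the regular locus, and put $A^e_R=A\otimes_RA^\op$.

\begin{lemma}\label{lm:CY}
There is an isomorphism $A\cong\hom_R(A,\omega)[-n]$ of $A^e_R$-modules. For every flat $R$-algebra $R'$ one has $HH^0(A\otimes_RR'/R')=R'$.
\end{lemma}

\begin{proof}
Let $M$ be an $A_R^e$-module such that $\hom_{A^e}(A,M)$ lies in non-negative degrees. The algebra $T=R\otimes_{R\otimes R}R$ lies in non-positive degrees and has $H^0(T)=R$. The module $A\otimes_{A^e}A^e_R=A\otimes_{R\otimes R}R$ carries an action of $T$, and its base change along $T\to R$ is $A$. Hence $\hom_{A^e_R}(A,M)\cong\hom_T(R,\hom_{A^e}(A,M))$, and so
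\begin{equation}\label{eq:linear}
 \Hom^0_{A_R^e}(A,M)=\Hom^0_{A^e}(A,M).
\end{equation}
For $M=A\otimes_RR'$, smoothness and flatness give $\Hom^*_{A^e}(A,M)=SH^*(X)\otimes_RR'$. This proves the second claim.

Put $A^*=\hom_R(A,\omega)$. By biduality, $A\otimes_\bC A^*\cong\hom_{R\otimes R}(A^*\otimes_\bC A,\omega\boxtimes\omega)$. Adjunction and Grothendieck duality for the diagonal give isomorphisms of $A^e$-modules
$$
 \hom_{A^e}(A,A\otimes_\bC A^*)\cong\hom_{R\otimes R}(A^*,\omega\boxtimes\omega)\cong\hom_R(A^*,\omega)\cong A.
$$
The left hand side is $A^*[-n]$ by Theorem \ref{th:input}(2). So \eqref{eq:linear} applies to $M=A^*[-n]$, and makes this isomorphism $R$-linear.
\end{proof}

The next argument combines Higman's criterion for separability with the Cardy relation, in the manner of \cite{Abo}.

\begin{lemma}\label{lm:azumaya}
Over the regular locus of $Y$, the algebra $A$ is derived Azumaya.
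\end{lemma}

\begin{proof}
We work over a regular affine open set $\Spec R'$ on which $\omega\cong R'[n]$. All morphism complexes are perfect over $R'$. Choose $E$ and $F$ with $\chi(E,F)\neq0$. Composition is a bimodule map $\hom(F,-)\otimes_{R'}\hom(-,F)\to\hom(-,-)$. By Lemma \ref{lm:CY} its $R'$-dual is a map in the opposite direction, and the composite is an element $\zeta$ of $HH^0=R'$. The dual map sends $\id_E$ to the tensor in $\hom(F,E)\otimes_{R'}\hom(E,F)$ which is inverse to the trace pairing. Hence $\zeta\tr(\id_E)=\pm\chi(E,F)$, and $\zeta$ is a unit.

So the diagonal bimodule is a retract of $\hom(F,-)\otimes_{R'}\hom(-,F)$. In particular $A$ is smooth and proper over $R'$. In each closed fiber, $F$ generates and has a separable graded endomorphism algebra, so the fiber is a finite product of copies of $\Perf\bC$. The Hochschild cochain complex over $R'$ is perfect and commutes with base change, and its fibers lie in degree zero. It is thus a vector bundle, of rank one by Lemma \ref{lm:CY}. So each fiber is a single copy of $\Perf\bC$. It follows that $A^e_R\to\hom_R(A,A)$ is a quasi-isomorphism over $R'$, as required.
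\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hms}]
A $cA$ point $y$ has a normal Gorenstein neighborhood on which $\omega\cong\mathcal{O}[n]$. The completion of $A$ at $y$ satisfies (C1) by Lemma \ref{lm:completion}, (C2) by Lemma \ref{lm:CY}, and (C3) by Lemma \ref{lm:azumaya}. It satisfies (C4), because its center $\widehat{\mathcal{O}}_{Y,y}$ has no non-trivial idempotent. So (1) follows from Theorem \ref{th:local}.

In the situation of (2), the same lemmas show that $\Perf A$ is a categorical crepant resolution of $Y$, and Theorem \ref{th:global} gives \eqref{eq:hms}. The Euler form of two twisted complexes is the product of their ranks. If it takes the value $\pm1$, then there is a twisted complex of rank $\pm1$, and its determinant trivializes $\alpha$.
\end{proof}

\begin{remark}
The type of the singularity enters through the nodal curve $O$. Its conductor is the maximal ideal, and this gives the bound \eqref{eq:count}. A general curve section of a $cD$ or $cE$ singularity is a cusp, whose conductor is smaller, and there the argument gives no bound on the number of ends of an indecomposable object.
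\end{remark}

\end{document}
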